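\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ff}{\overline{f}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Schmidt rank and integer points: polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorems of Birch and Schmidt on integer points require the rank of a form to be exponential in its degree $d$. We prove two results for which a polynomial bound is enough. First, an integral form of Schmidt rank at least $d^{C\log(1/\eps)}$ takes at least $P^{d^{1-\eps}}$ values on the box of side $P$. Second, the Hasse principle holds for $100\%$ of the members of every base point free linear system of forms in at least $4d+4$ variables. The same is true, for nonsingular zeros, in every linear system spanned by at least $4d+3$ forms whose Schmidt rank exceeds $(d-1)(4d+3)$.
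\end{abstract}

\maketitle

\section{Introduction}

Let $\ff=(f_1,\ldots,f_s)$ be a collection of forms of degree $d\ge2$ in $n$ variables with integer coefficients. We view it as a map $\Z^n\to\Z^s$, and for $\la\in\C^s$ we set $\la\cdot\ff=\sum\la_if_i$.

\begin{definition}
(i) The {\it Schmidt rank} $\rk^S(f)$ of a form $f$ is the least $r$ such that $f$ is a sum of $r$ reducible complex forms. We write $\rk^S(\ff)$ for the minimum of $\rk^S(\la\cdot\ff)$ over $\la\neq0$.

\noindent
(ii) Let $c(f)$ be the codimension of $\{\nabla f=0\}$ in $\C^n$, and let $b(\ff)$ be the minimum of $c(\la\cdot\ff)$ over $\la\ne0$. Let $c'(\ff)$ be the codimension of the locus where the Jacobi matrix of $\ff$ has rank $<s$.
\end{definition}

These invariants satisfy
\begin{equation}\label{ranks}
\rk^S(\ff)\le(d-1)\,b(\ff),\qquad c'(\ff)\ge b(\ff)-s+1.
\end{equation}
The first inequality is due to Kazhdan, Lampert and Polishchuk \cite[Thm.\ 1.4]{KLP}. The second follows by taking the union of the singular loci over $\la\in\P^{s-1}$.

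Schmidt \cite{Schmidt} used the rank in order to count integer points. By \eqref{ranks}, the passage from the rank to the singular locus costs only a factor linear in $d$. The passage from the singular locus to integer points is much more expensive. Birch's asymptotic formula \cite{Birch} requires $c(f)>(d-1)2^d$, because each step of Weyl differencing doubles the number of variables. The refinements in \cite{BP} and \cite{DW} lower the threshold to $(d-\sqrt d+O(1))2^d$ (see also \cite{DW2}). Over ${\mathbb F}_q(t)$, with $q$ large and of characteristic $>d$, Hase-Liu \cite{HL} showed that a number of variables quadratic in $d$ suffices. His proof rests on complete exponential sums over the constant field. Our goal is to obtain bounds polynomial in $d$ over $\Z$.

Our first result concerns the set of values. On $[-P,P]^n$ a form takes $O(P^d)$ values, and in Birch's range this order is attained. With fewer variables one can use upper bounds for the fibres. Those of Heath-Brown \cite{HB1} and Marmon \cite{Marmon} give almost $P^3$ and almost $P^4$ values, and these arguments use one differencing step for each additional power of $P$.

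\begin{theorem}\label{values-thm}
There is an absolute constant $C$ with the following property. Let $0<\eps\le1/2$ and assume that
$$b(\ff)\ge s\cdot d^{\,C\log(1/\eps)}.$$
Then there exists $\kappa>0$ such that the following holds for all large $P$.

\noindent
(i) Every set $A\subset[-P,P]^n\cap\Z^n$ with $|A|\ge P^{n-\kappa}$ satisfies
$$|\ff(A)|\ge P^{\,sd^{1-\eps}}.$$

\noindent
(ii) All but at most $P^{n-\kappa}$ of the integer points of $[-P,P]^n$ lie in fibres of $\ff$ that contain at most $(2P+1)^nP^{-sd^{1-\eps}}$ of these points.
\end{theorem}

By \eqref{ranks}, we can replace $b(\ff)$ with $\rk^S(\ff)$ after enlarging $C$. For fixed $\eps$ the bound is polynomial in $d$. Taking $\eps=\eta/\log d$ gives a nearly optimal number of values under a nearly polynomial bound.

\begin{cor}
Let $0<\eta\le1/3$. If $\rk^S(f)\ge d^{\,C\log(\eta^{-1}\log d)}$, then $f$ represents $\gg X^{1-\eta}$ integers in $[-X,X]$.
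\end{cor}

Our second result concerns rational zeros. We say that a form satisfies the {\it smooth Hasse principle} if it has a nonsingular zero over $\Q$ whenever it has one over $\R$ and over every $\Q_p$.

\begin{theorem}\label{hasse-thm}
Let $F=(f_1,\ldots,f_R)$ be integral forms of degree $d$. Assume that some collection $\ff$ of $4d+3$ of their linear combinations has $c'(\ff)\ge2$. Then $\la\cdot F$ satisfies the smooth Hasse principle for all $\la\in\Z^R$ outside a set of density zero.
\end{theorem}

\begin{cor}\label{hasse-cor}
The conclusion of Theorem \ref{hasse-thm} holds in each of the following cases.

\noindent
(i) $R\ge4d+3$ and $\rk^S(F)>(d-1)(4d+3)$.

\noindent
(ii) $n\ge4d+4$ and the forms $f_i$ have no common zero in $\P^{n-1}(\C)$.
\end{cor}

Two special cases of (ii) are known in better ranges. Br\"udern and Dietmann \cite{BD} treated diagonal forms with $n\ge3d+2$. Browning, Le Boudec and Sawin \cite{BLS} treated the complete linear system with $n>d$, apart from cubic surfaces. See \cite{Yeon}, \cite{FY} for some thin subsets of the complete system. Our proof follows the second moment method of \cite{BD} and \cite{BLS}. The new point is that the condition $c'(\ff)\ge2$ alone controls the second moment, so that the shape of the forms plays no role.

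These results fall short of a polynomial version of Birch's theorem. Theorem \ref{values-thm} says nothing about a prescribed fibre, and Theorem \ref{hasse-thm} says nothing about a prescribed hypersurface.

In the proof of Theorem \ref{values-thm} we replace Cauchy--Schwarz with the chain rule for Shannon entropy, so that losses add up instead of multiplying. We compare the value of $\ff$ at a random point with its restriction to a random plane. Several ingredients are borrowed.
\begin{itemize}
\item Shifting by multiples of a part of the modulus comes from the $q$-analogue of van der Corput's method \cite{HB1}.
\item Congruences between values at $p$-adically close points come from the determinant method \cite{HB2}.
\item Recovering a polynomial from sampled values comes from the theory of extractors \cite{TZS}, and so does the link between algebraic independence and entropy \cite{DGW}.
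\item Conditionally independent trials are used as in \cite{Tao}.
\end{itemize}

\section{Entropy of the values}

In this section implied constants may depend on the forms and on fixed parameters such as $\eps$. They do not depend on the quantities $P$, $Z$, $D$, on the boxes or on the random variables.

\subsection{Elementary observations}

For $m\ge1$ let us write
$$\ff(y_0+z_1y_1+\ldots+z_my_m)=\sum_{|\mu|\le d}G_\mu(y)z^\mu,\qquad y=(y_0,\ldots,y_m).$$
We denote by $\ff^{[m]}=(G_\mu)$ the resulting collection of $s\binom{d+m}{m}$ forms of degree $d$ in $y$.

\begin{lemma}\label{derived-lem}
One has $b(\ff^{[m]})\ge b(\ff)$.
\end{lemma}

\begin{proof}
As in \cite[Prop.\ 3.1]{KLP}, we restrict to a diagonal. Let $g=\sum_\mu\la_\mu\cdot G_\mu$ be a nontrivial combination. For $w\in\C^{m+1}$, the restriction of $g$ to the subspace $\{(w_0x,\ldots,w_mx)\}$ is $\la(w)\cdot\ff(x)$. Here $\la(w)$ is a vector-valued form whose coefficients are nonzero multiples of the $\la_\mu$, so we can choose $w$ with $\la(w)\neq0$. Then the cone $\{\nabla g=0\}$ meets this subspace in codimension $\ge b(\ff)$. Hence $c(g)\ge b(\ff)$.
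\end{proof}

We write $H$ for Shannon entropy. Suppose that a random variable $X$ takes at most $N$ values, and that it is a function of $Y$ outside an event $E$ determined by $Y$. Then
\begin{equation}\label{fano}
H(X\mid Y)\le\Pr(E)\log N.
\end{equation}

\begin{definition}
A random element of a finite set $\Om$ is {\it $D$-flat on $\Om$} if it takes each value with probability at most $D/|\Om|$. A {\it box} is a product of finite intervals in $\Z$.
\end{definition}

\begin{lemma}\label{resample-lem}
Let $(y,z)$ be $D$-flat on $\Om\times\mathcal Z$. Let $\mathbf z=(z^1,\ldots,z^M)$ consist of copies of $z$ that are conditionally independent given $y$, so that each $(y,z^j)$ has the law of $(y,z)$.

\noindent
(i) For every function $\phi$ one has $H(\phi(y))\le H(\phi(y)\mid\mathbf z)+M\log D$.

\noindent
(ii) Let $\mathcal B\subset\mathcal Z$ be a set depending on $z^1,\ldots,z^{j-1}$, with $|\mathcal B|\le\beta|\mathcal Z|$. Then $\Pr(z^j\in\mathcal B)\le\beta D$.
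\end{lemma}

\begin{proof}
(i) We have $H(z\mid y)\ge H(y,z)-\log|\Om|\ge\log|\mathcal Z|-\log D$. So the mutual information of $y$ and $\mathbf z$, which equals $H(\mathbf z)-MH(z\mid y)$, is at most $M\log D$.

\noindent
(ii) Given $y=a$ and the earlier copies, each value of $z^j$ has probability at most $D/(|\Om||\mathcal Z|\Pr(y=a))$. Now sum over $\mathcal B$ and average over $a$.
\end{proof}

\subsection{Values modulo $d$th powers}

\begin{definition}
Let $\ell$ and $A$ be positive integers and let $\delta\ge0$. We say that $\ff$ has {\it property $U(\ell,A,\delta)$} if
$$H(\ff(x)\bmod Q^d)\ge(1-\delta)\,s\log Q^d-O(\log2D)$$
whenever $Z$ is a large integer, $Q$ is a product of $\ell$ distinct primes in $[Z,2Z]$, and $x$ is $D$-flat on a box with all sides $\ge Z^A$, where $D\ll Z^{1/2}$.
\end{definition}

When the box is as large as the modulus, this property follows from algebraic independence.

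\begin{lemma}\label{base-lem}
If $b(\ff)\ge s$ then $\ff$ has property $U(1,d,0)$.
\end{lemma}

\begin{proof}
By \eqref{ranks}, some $s\times s$ minor $J$ of the Jacobi matrix is nonzero. It stays nonzero modulo the large prime $p=Q$. The vector $x$ lies in each class modulo $p^d$ with probability $O(Dp^{-dn})$. Hence the event $E=\{p\mid J(x)\}$ has probability $O(D/p)$.

By B\'ezout's theorem and Hensel's lemma, each element of $(\Z/p^d)^s$ has $O(p^{d(n-s)})$ preimages in $(\Z/p^d)^n$ at which $J$ is a unit. So, conditionally on the complement of $E$, each value of $\ff(x)\bmod p^d$ has probability $O(Dp^{-ds})$. The entropy is therefore at least
$$(1-O(D/p))(s\log p^d-\log D-O(1)),$$
which gives the claim.
\end{proof}

The next lemma is the key step. It multiplies the number of primes by $L$, and the price is a single passage to $\ff^{[m]}$, however large $L$ is.

\begin{lemma}\label{key-lem}
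Let $m,a,L$ be positive integers. Set $M=\binom{d+m}{m}$, and let $M'$ be the number of $\mu\in\Z_{\ge0}^m$ with $a|\mu|<d$. If $\ff^{[m]}$ has property $U(\ell',A',\delta')$, then $\ff$ has property $U(\ell,A,\delta)$ with
$$\ell=L\ell',\qquad A=A'+a\ell+1,\qquad\delta=\delta'+LM'/M.$$
\end{lemma}

\begin{proof}
Let $x$ be $D$-flat on a box $\Om$ with sides $\ge Z^A$. Write $Q=Q_1\cdots Q_L$, where each $Q_i$ is a product of $\ell'$ primes. Fix $i$ and set
$$q=Q_i^d,\qquad K=Q_1\cdots Q_{i-1}.$$
By the chain rule, it is enough to prove that
\begin{equation}\label{cond-eq}
h:=H(\ff(x)\bmod q\mid\ff(x)\bmod K^d)\ge(1-\delta)\,s\log q-O(\log2D).
\end{equation}

\step{Step 1. A random plane through $x$.}
Choose integer vectors $y_1,\ldots,y_m\in[0,Z^{A'})^n$ and $z\in[0,Z)^m$ uniformly, independently of each other and of $x$. Define $y_0$ by
$$x=y_0+K^a(z_1y_1+\ldots+z_my_m).$$
Since $|x-y_0|\ll Z^A$, the vector $y_0$ lies in a box containing $\Om$ and of cardinality $O(|\Om|)$. Thus $y=(y_0,\ldots,y_m)$ lies in a box $\Om'$ with sides $\ge Z^{A'}$, and $(y,z)$ is $O(D)$-flat on $\Om'\times[0,Z)^m$. In particular $y$ is $O(D)$-flat on $\Om'$. So for $G=\ff^{[m]}$ we have
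\begin{equation}\label{lower-eq}
H(G(y)\bmod q)\ge(1-\delta')\,sM\log q-O(\log2D).
\end{equation}

\step{Step 2. Interpolation modulo $q$.}
Take $\mathbf z=(z^1,\ldots,z^M)$ as in Lemma \ref{resample-lem}. The points $x^j=y_0+K^a\sum_kz^j_ky_k$ all have the same law as $x$, and
\begin{equation}\label{expand-eq}
\ff(x^j)=\sum_{|\mu|\le d}K^{a|\mu|}G_\mu(y)\,(z^j)^\mu.
\end{equation}
Let $E$ be the event that the $M\times M$ matrix $((z^j)^\mu)$ is singular modulo some prime $p\mid q$.

For each $j\le M$ there is a nonzero polynomial over ${\mathbb F}_p$ of degree $\le d$ vanishing at $z^1,\ldots,z^{j-1}$. If it does not vanish at $z^j$, then the $j$th row is not in the span of the earlier ones. By the Schwartz--Zippel lemma, its zeros have density $\le d/Z$ in $[0,Z)^m$. Hence Lemma \ref{resample-lem}(ii) gives $\Pr(E)\ll D/Z$.

Since $K$ is prime to $q$, outside $E$ the vector $G(y)\bmod q$ is determined by $\mathbf z$ and the values $\ff(x^j)\bmod q$.

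\step{Step 3. The values modulo $K^d$ carry little information.}
Set
$$\Lambda=(G_\mu(y)\bmod K^d)_{a|\mu|<d}.$$
By \eqref{expand-eq}, each $\ff(x^j)\bmod K^d$ is a function of $(\Lambda,\mathbf z)$. Therefore
$$H(\ff(x^j)\bmod q\mid\Lambda,\mathbf z)\le h.$$
We also have $H(\Lambda)\le sM'\log K^d\le sM'L\log q+O(1)$. Using Lemma \ref{resample-lem}(i), Step 2 and \eqref{fano}, we get
\begin{align*}
H(G(y)\bmod q)&\le H(\Lambda)+H(G(y)\bmod q\mid\Lambda,\mathbf z)+O(\log2D)\\
&\le sM'L\log q+Mh+O(\log2D).
\end{align*}
Together with \eqref{lower-eq}, this gives \eqref{cond-eq}.
\end{proof}

\begin{prop}\label{mod-prop}
(i) Let $a\ge2$ be an integer, and let $k\ge0$ be minimal with $a^{2^k}\ge d$. If $b(\ff)\ge s\binom{d+2}{2}^k$, then $\ff$ has property $U(\ell,2a\ell,36/a)$ for some $\ell$.

\noindent
(ii) There is an absolute constant $C_1$ such that the following holds for $0<\theta\le1/10$. If $b(\ff)\ge s\cdot d^{\,C_1\log(\theta^{-1}\log d)}$, then $\ff$ has property $U(\ell,4\ell,37\theta)$ for some $\ell$.
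\end{prop}

\begin{proof}
(i) We use induction on $k$. The case $k=0$ follows from Lemma \ref{base-lem}. Let $k>0$, so that $a<d$. By Lemma \ref{derived-lem} and the induction assumption applied to $a^2$, the collection $\ff^{[2]}$ has property $U(\ell',2a^2\ell',36/a^2)$.

Now apply Lemma \ref{key-lem} with $m=2$ and $L=3a$. We get $\ell=3a\ell'$ and $A=5a^2\ell'+1\le2a\ell$. Moreover,
$$\frac{M'}{M}\le\frac{(d/a+1)(d/a+2)}{d^2}\le\frac6{a^2}.$$
Hence $\delta\le36/a^2+18/a\le36/a$.

\noindent
(ii) Set $e=\lceil1/\theta\rceil$. We will use Lemma \ref{key-lem} with $a=2$ and $L=2e$. First we choose $m$. With $u_i=d/i$ we have
$$M=\prod_{i=1}^m(1+u_i),\qquad M'\le\prod_{i=1}^m(1+u_i/2).$$
For $0<u\le d$ one has
$$\log\frac{1+u}{1+u/2}\ge\frac{u}{2+2u}\ge\frac{\log(1+u)}{4\log(d+1)}.$$
Thus $M\le(M/M')^{4\log(d+1)}$. Let $m$ be minimal with $M/M'\ge L/\theta$. Increasing $m$ by one multiplies $M$ by at most $d+1$, so
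$$M\le(d+1)(L/\theta)^{4\log(d+1)}=d^{O(\log(1/\theta))}.$$

In part (i) we always have $k\le1+\log_2\log_2d$. So for $C_1$ large, part (i) and Lemma \ref{derived-lem} show that $\ff^{[m]}$ has property $U(\ell',2e\ell',36\theta)$. Lemma \ref{key-lem} now gives $\ell=2e\ell'$, $A=3\ell+1\le4\ell$ and $\delta\le37\theta$.
\end{proof}

\subsection{Passing to a smaller box}

The moduli in Proposition \ref{mod-prop} reach only $P^{d/4}$ on a box of side $P$. To go further we use lines. For a random integer vector $x\in[-P,P]^n$ let us set
$$\Delta(\ff,x,P)=\log P-\frac{H(\ff(x))}{sd}.$$

\begin{lemma}\label{scale-lem}
Let $0<\theta\le1/10$, and assume that $\ff$ has property $U(\ell,4\ell,37\theta)$. Let $x$ be $D$-flat on $[-P,P]^n$, where $D$ is at most a sufficiently small fixed power of $P$. Then there exist $P'\asymp P^{7/8-\theta}$ and an $O(D)$-flat vector $y$ on $[-P',P']^{2n}$ such that
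$$\Delta(\ff,x,P)\le\Delta(\ff^{[1]},y,P')+11\theta\log P+O(\log2D).$$
\end{lemma}

\begin{proof}
Let $Z=\lfloor P^{1/(4\ell)}\rfloor$, and let $Q\asymp P^{1/4}$ be a product of $\ell$ distinct primes in $[Z,2Z]$. Reduction from modulus $Q^d$ to modulus $Q^k$ loses at most $s(d-k)\log Q$ of entropy. Hence for $0\le k\le d$ we have
\begin{equation}\label{Qk-eq}
H(\ff(x)\bmod Q^k)\ge s(k-37\theta d)\log Q-O(\log2D).
\end{equation}

\step{Step 1. A random line through $x$.}
Choose a primitive $v\in\Z^2$ with $|v|\asymp Q^{1/2}$. Choose $u\in\Z^2$ with $\det(u,v)=Q$, and reduce it modulo $v$ so that $|u|\ll Q^{1/2}$. Set $T=P^\theta$ and $z(t)=u+tv$. Then
\begin{equation}\label{det-eq}
\det(z(t),z(t'))=Q(t'-t).
\end{equation}
Let $\mathcal T$ be the set of integers $t\in[T,2T]$ for which $z(t)$ is primitive. A prime dividing $z(t)$ must divide $Q$, and each such prime excludes at most one residue class. So $|\mathcal T|\asymp T$. For $t\in\mathcal T$ we have $|z(t)|\asymp B:=TQ^{1/2}$.

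Let $P'$ be a large constant multiple of $P/B$. Note that $B^2=o(P)$. So for each integer $\xi\in[-P,P]$, the equation $z_0(t)\eta_0+z_1(t)\eta_1=\xi$ has $\gg P/B^2$ integer solutions in $[-P',P']^2$.

Choose $t\in\mathcal T$ uniformly and independently of $x$. Then choose $y=(y_0,y_1)\in[-P',P']^{2n}$ uniformly among the integer solutions of
$$x=z_0(t)y_0+z_1(t)y_1.$$
Each value of $(y,t)$ has probability $\ll DP^{-n}T^{-1}(B^2/P)^n$. Thus $(y,t)$ is $O(D)$-flat on $[-P',P']^{2n}\times\mathcal T$.

\step{Step 2. Congruences between the values.}
Take copies $\mathbf t=(t_0,\ldots,t_d)$ as in Lemma \ref{resample-lem}. They are distinct outside an event of probability $O(D/T)$. The vector-valued binary form $\phi(z)=\ff(z_0y_0+z_1y_1)$ has coefficients $\ff^{[1]}(y)$. Each of the values $V_k=\phi(z(t_k))$ has the same law as $\ff(x)$.

Suppose that the $t_k$ are distinct. Then $\mathbf t,V_0,\ldots,V_d$ determine $\phi$. We claim that $\mathbf t,V_0,\ldots,V_{k-1}$ determine $V_k\bmod Q^k$. Indeed, consider an integral binary form vanishing at the primitive vectors $z(t_0),\ldots,z(t_{k-1})$. By Gauss's lemma it is divisible in $\Z[z]$ by $\prod_{i<k}\det(z(t_i),z)$. By \eqref{det-eq}, its value at $z(t_k)$ is divisible by $Q^k$. This proves the claim.

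\step{Step 3. Comparing entropies.}
Lemma \ref{resample-lem}(i), \eqref{fano} and \eqref{Qk-eq} now give, up to an error $O(\log2D)$,
\begin{align*}
H(\ff^{[1]}(y))&\le\sum_{k=0}^dH(V_k\mid\mathbf t,V_0,\ldots,V_{k-1})\le\sum_{k=0}^dH(V_k\mid V_k\bmod Q^k)\\
&\le(d+1)\Bigl(H(\ff(x))-sd\bigl(\tfrac12-37\theta\bigr)\log Q\Bigr).
\end{align*}
Divide by $s(d+1)d$, and use $\log P=\log P'+\log T+\frac12\log Q+O(1)$. The assertion follows, since $\log T+37\theta\log Q\le11\theta\log P+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{values-thm}}\hfill

\step{Step 1. Reduction to an entropy bound.}
We will find $\gamma>0$ such that
\begin{equation}\label{goal-eq}
H(\ff(x))\ge(sd^{1-\eps}+\gamma)\log P-O(\log2D)
\end{equation}
whenever $x$ is $D$-flat on $[-P,P]^n$ and $D$ is at most a sufficiently small fixed power of $P$.

This implies (i). Indeed, if $x$ is uniform on $A$, then $D\ll P^\kappa$ and $H(\ff(x))\le\log|\ff(A)|$, so it suffices to take $\kappa$ small. To get (ii), apply (i) to the union of the fibres that violate the stated bound. There are fewer than $P^{sd^{1-\eps}}$ such fibres.

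\step{Step 2. The case $d^\eps\ge360$.}
Set $a=\lfloor d^\eps/5\rfloor$. Then $a\ge72$ and $a\ge d^{\eps/2}$. So in Proposition \ref{mod-prop}(i) we have $k\le1+\log_2(2/\eps)$, and its hypothesis holds for $C$ large. We use it with $Z=\lfloor P^{1/(2a\ell)}\rfloor$, so that $Q\asymp P^{1/(2a)}$. This gives
$$H(\ff(x))\ge\frac{sd}{4a}\log P-O(\log2D)\ge\frac54sd^{1-\eps}\log P-O(\log2D).$$

\step{Step 3. The case $d^\eps<360$.}
Now $\log d\ll1/\eps$. Set $\theta=\eps/200$, and let $k\ll\log(1/\eps)$ be minimal with $(7/8)^k\le\theta$. Define $\ff_0=\ff$ and $\ff_{j+1}=\ff_j^{[1]}$. Then $\ff_j$ consists of $s(d+1)^j$ forms, and $b(\ff_j)\ge b(\ff)$. Hence, for $C$ large, Proposition \ref{mod-prop}(ii) applies to $\ff_0,\ldots,\ff_{k-1}$.

Apply Lemma \ref{scale-lem} $k$ times. The successive scales satisfy $\log P_j\le(7/8)^j\log P$. At the last scale we use the trivial bound $\Delta\le\log P_k$. We obtain
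$$\Delta(\ff,x,P)\le\Bigl(\theta+11\theta\sum_{j\ge0}(7/8)^j\Bigr)\log P+O(\log2D)=89\theta\log P+O(\log2D).$$
Since $1-89\theta>1-\eps/2\ge2^{-\eps}\ge d^{-\eps}$, this proves \eqref{goal-eq}. \qed

\section{Linear systems}

\subsection{The geometric sieve}

We will use Bhargava's form of the Ekedahl sieve \cite[Thm.\ 3.3]{Bh}. Let $Y\subset{\mathbb A}^N_\Z$ be a closed subscheme of codimension $k\ge2$. Consider the integer points of size $O(P)$ that reduce into $Y$ modulo some prime $p>w$. Their number is
\begin{equation}\label{sieve-eq}
O\bigl(P^Nw^{1-k}+P^{N-k+1}\bigr).
\end{equation}

\subsection{Proof of Theorem \ref{hasse-thm}}\hfill

\medskip

Set $s=4d+3$. The condition $c'(\ff)\ge2$ is open, so we can take the linear combinations to be rational. After a change of basis in $GL_R(\Z)$ we have $\ff=(f_1,\ldots,f_s)$.

Let $\mathcal U\subset{\mathbb A}^n_\Z$ be the open subscheme where $\ff\ne0$ and the Jacobi matrix of $\ff$ has rank $s$. Its complement has codimension $\ge2$ over $\Q$, and hence modulo all large primes. The map $[\ff]:\mathcal U\to\P^{s-1}$ is smooth.

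Fix a large number $w$ and let $S=\{\infty\}\cup\{p\le w\}$. We will show that the exceptional $\la$ have upper density $O(1/w)$. The constants in the terms $O(1/w)$ and $O(p^{-2})$ below depend only on $F$. Other constants may depend on $w$ and on the weights chosen in Step 1.

\step{Step 1. Localization.}
Let $\mathcal L\subset(-1,1)^R\times\prod_{p\le w}\Z_p^R$ be the set of $(\la_v)$ such that each $\la_v\cdot F$ has a nonsingular zero over $\Q_v$. This set is open. It is a product of semialgebraic sets (see \cite{Mac} for the $p$-adic factors), so its boundary has measure zero. For dimension reasons, a nonsingular zero can be moved into $\mathcal U(\Q_v)$. For finite $v$ it can also be scaled to be integral.

Near any point of $\mathcal L$ we can therefore choose, for each $v\in S$, a weight $\om_v\ge0$ with compact support in $\mathcal U(\Q_v)$, on which $\la_v\cdot\nabla F\ne0$, such that the local density
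$$\sigma_v(\la_v)=\int\om_v(x)\,\delta(\la_v\cdot F(x))\,dx$$
is positive and continuous. Here $\delta$ is the Dirac distribution, $\om_\infty$ is smooth, and $\om_p$ is the indicator function of a ball in $\Z_p^n$. Set $\sigma=\prod_{v\in S}\sigma_v$.

Let $\Om=\prod_{v\in S}\Om_v$, where $\Om_\infty\ge0$ is smooth and each $\Om_p$ is the indicator function of a ball. We take its support to be in such a neighbourhood, and so small that $\sigma$ varies on it by a factor of at most $1+1/w$. For $\la\in\Z^R$ and large $X$, write $\Om(\la)=\Om_\infty(\la/X)\prod_{p\le w}\Om_p(\la)$.

There is a finite sum of such functions $\Om$ that is at most $1_{\mathcal L}$ and has integral within $1/w$ of the measure of $\mathcal L$. So it is enough to prove that
\begin{equation}\label{hasse-goal}
\liminf_{X\to\infty}X^{-R}\sum_{\la\text{ soluble}}\Om(\la)\ge(1-O(1/w))\int\Om,
\end{equation}
where ``soluble'' means that $\la\cdot F$ has a nonsingular rational zero.

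For $p>w$ let $\om_p$ and $\Om_p$ be the indicator functions of $\mathcal U(\Z_p)$ and $\Z_p^R$. Set $P=X^{1/(2d+1)}$ and
$$\om(x)=\om_\infty(x/P)\prod_p\om_p(x),\qquad N(\la)=XP^{d-n}\sum_{x\in\Z^n,\ \la\cdot F(x)=0}\om(x).$$
If $\Om(\la)N(\la)>0$ then $\la$ is soluble. We will estimate the moments
$$m_j=X^{-R}\sum_\la\Om(\la)N(\la)^j,\qquad j=1,2.$$

\step{Step 2. Summing over $\la$.}
Let $j\in\{1,2\}$. Let $\mathbf x=(x_1,\ldots,x_j)$ consist of points in the support of $\om$ for which the vectors $F(x_i)$ are linearly independent. Let $g$ be the greatest common divisor of the coordinates of $\bigwedge_iF(x_i)$. The lattice of integer vectors $\la$ orthogonal to all the $F(x_i)$ has covolume
$$\nu=\Bigl\|\bigwedge_iF(x_i)\Bigr\|\big/g\ll P^{2d}.$$
Its successive minima are $\ge1$, so it has a basis of vectors of length $\ll P^{2d}=X/P$.

For each place $v$ define
$$K_v(\mathbf x)=\int\Om_v(\la)\prod_i\delta(\la\cdot F(x_i))\,d\la,$$
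and set $K(\mathbf x)=K_\infty(\mathbf x/P)\prod_pK_p(\mathbf x)$. Explicitly, $K_p$ is $|g|_p^{-1}$ times the proportion of the lattice on which $\Om_p=1$. Likewise, $K_\infty$ is the integral of $\Om_\infty$ over the orthogonal subspace, divided by the norm of the wedge product. Comparing a Riemann sum with the integral, we get
\begin{equation}\label{lattice-eq}
X^{j-R}P^{jd}\sum_{\la\perp F(x_1),\ldots,F(x_j)}\Om(\la)=K(\mathbf x)+O(P^{jd-1}/\nu),\qquad K(\mathbf x)\ll P^{jd}/\nu.
\end{equation}
By Fubini's theorem on the incidence variety, for $v\in S$ we have
\begin{equation}\label{fubini-eq}
\int K_v(\mathbf x)\prod_i\om_v(x_i)\,d\mathbf x=\int\Om_v\sigma_v^j.
\end{equation}

\step{Step 3. The first moment.}
For $j=1$ we have $\nu\asymp P^d$, and $K_p=1$ for $p>w$. The condition $x\in\mathcal U(\Z_p)$ removes a proportion $O(p^{-2})$ of the points. By \eqref{sieve-eq}, the primes $p>w'$ together remove a proportion that tends to zero as $w'\to\infty$. Hence the Chinese remainder theorem, \eqref{lattice-eq} and \eqref{fubini-eq} give
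\begin{equation}\label{m1-eq}
\liminf_{X\to\infty}m_1\ge(1-O(1/w))\int\Om\sigma.
\end{equation}

\step{Step 4. Pairs with nearly proportional values.}
For $x_1,x_2$ in the support of $\om$, set $W=\ff(x_1)\wedge\ff(x_2)$. By the {\it proportion} of pairs with some property we mean their number divided by $P^{2n}$. The smoothness of $[\ff]$ gives three estimates.

\begin{itemize}
\item[(a)] For $1/P\le\rho\le1$, the proportion with $\|W\|\le\rho P^{2d}$ is $\ll\rho^{s-1}$. Indeed, $[\ff]$ is a submersion near the support of $\om_\infty$.

\item[(b)] For $q\le P$, the proportion with $q\mid W$ is $\ll q^{3/2-s}$. Indeed, fix $x_1$. By B\'ezout's theorem and Hensel's lemma, the $x_2$ in the support of $\om_p$ with $p^k\mid W$ have measure $O(p^{k(1-s)})$. For $p>w$ the constant here depends only on $F$. The product of the constants over $p\mid q$ is $O(q^{1/2})$.

\item[(c)] The proportion for which $W$ is divisible by a prime $p>P$ is $\ll P^{2-s}$. This is \eqref{sieve-eq} for the closure of $\mathcal U\times_{\P^{s-1}}\mathcal U$, which has codimension $s-1$.
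\end{itemize}

By (a), the pairs with $W=0$ have proportion $\ll P^{1-s}$. Using \eqref{lattice-eq} with $j=1$, we see that they contribute $\ll XP^dP^{1-s}=o(1)$ to $m_2$.

For $W\neq0$, let $g'$ be the greatest common divisor of its coordinates, and set
$$\Gamma=P^{2d}g'/\|W\|.$$
Since $g\mid g'$, we have $P^{2d}/\nu\le\Gamma\le P^{2d}$. Suppose that $\Gamma>M$, where $1\le M\le P^2$. Then either $\|W\|<M^{-1/2}P^{2d}$ or $g'>M^{1/2}$. In the second case $g'$ has a prime factor $>P$ or a divisor in $(M^{1/4},P]$. So by (a), (b) and (c), the pairs with $\Gamma>M$ have proportion
$$\ll M^{-(s-5/2)/4}=M^{-d-1/8}.$$
Now fix $M_0$. We sum this bound over dyadic $M\in[M_0,P^2]$, and use $\Gamma\le P^{2d}$ for the pairs with $\Gamma>P^2$. By \eqref{lattice-eq}, the pairs with $\Gamma>M_0$ contribute
\begin{equation}\label{tail-eq}
O(M_0^{-1}+P^{-1/4})
\end{equation}
to $m_2$.

\step{Step 5. Conclusion of the proof.}
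On the remaining pairs we have $K\ll M_0$ and $g'\ll M_0$. In particular, $K_p=1$ for all $p>w'$, provided that $w'$ is large in terms of $M_0$. The error terms in \eqref{lattice-eq} contribute $o(1)$.

To get an upper bound we drop the conditions $\om_p$ for $p>w'$, and replace $K$ by the minimum of $O(M_0)$ and the product of the remaining factors $K_v$. This function is bounded, and it is continuous outside a closed set of measure zero. So its average converges to the corresponding integral, which is at most the product of the local integrals.

For $v\in S$ the local integral is given by \eqref{fubini-eq}. For $p>w$ we have $K_p\le|g'|_p^{-1}$. By the estimate used in (b), the local integral is then at most
$$1+\sum_{k\ge1}p^k\cdot O(p^{k(1-s)})=1+O(p^{-2}).$$
Letting $M_0\to\infty$ in \eqref{tail-eq}, we obtain
$$\limsup_{X\to\infty}m_2\le(1+O(1/w))\int\Om\sigma^2.$$
By the Cauchy--Schwarz inequality, the left side of \eqref{hasse-goal} is at least $\liminf m_1^2/m_2$. Since $\sigma$ varies by a factor of at most $1+1/w$ on the support of $\Om$, the last bound and \eqref{m1-eq} imply \eqref{hasse-goal}. \qed

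\begin{proof}[Proof of Corollary \ref{hasse-cor}]
Let $s=4d+3$.

\noindent
(i) By \eqref{ranks}, the collection $\ff=(f_1,\ldots,f_s)$ has $b(\ff)\ge s+1$, and hence $c'(\ff)\ge2$.

\noindent
(ii) The map $F:\C^n\to\C^R$ is finite. By generic smoothness, the locus where its differential has rank $k$ has dimension at most $k$. Let $\ff=AF$, where $A$ is an $s\times R$ matrix. At a point where $dF$ has rank $k\ge s$, the condition $\rk(A\,dF)<s$ has codimension $k-s+1$ in the space of matrices $A$. So for generic $A$, the locus where the Jacobi matrix of $\ff$ has rank $<s$ has dimension at most $s-1\le n-2$.
\end{proof}

\end{document}
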